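\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\Om}{\Omega}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\ep}{\epsilon}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{Gradient potential estimates under a lower Ricci curvature bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that if $-\Delta_p u=\mu$, where $1<p<\infty$ and $\mu$ is a signed measure, then $|\nabla u|^{p-1}$ is controlled pointwise by the linear Riesz potential of $|\mu|$ on every complete manifold with Ricci curvature bounded below, and more generally on every ${\rm RCD}(-K,N)$ space. The constant depends only on $p$ and $N$. The Euclidean proofs use a modulus of continuity for gradients of $p$-harmonic functions, which does not exist in this setting. The result holds for all operators $\dv(g(|\nabla u|)\nabla u/|\nabla u|)$ such that $tg'(t)/g(t)$ stays between two positive constants. We also obtain universal oscillation estimates of every order $\alpha\in[0,1]$ and a nonlinear Stein theorem.
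\end{abstract}

\tableofcontents

\section{Introduction and main results}

This paper deals with pointwise gradient bounds for the equation
\begin{equation}\label{eq}
-\dv (A(\nabla u))=\mu,\qquad A(\xi)=g(|\xi|)\frac{\xi}{|\xi|},
\end{equation}
in an open subset $\Om$ of an ${\rm RCD}(-K,N)$ space $(X,\dd,\mm)$, where $K\ge0$, $1<N<\infty$ and $\supp\mm=X$. Examples of such spaces are complete $N$-dimensional Riemannian manifolds with ${\rm Ric}\ge -K$ and their measured Gromov--Hausdorff limits, collapsed or not. The datum $\mu$ is a signed measure of finite total variation. The function $g\in C^1(0,\infty)$ is positive and satisfies, for some $\La\ge1$,
\begin{equation}\label{gcond}
\La^{-1}\le \frac{t g'(t)}{g(t)}\le \La,\qquad t>0.
\end{equation}
The model case is $g(t)=t^{p-1}$, $1<p<\infty$, that is,
\begin{equation}\label{plap}
-\Delta_p u:=-\dv(|\nabla u|^{p-2}\nabla u)=\mu .
\end{equation}
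For a nonnegative measure $\nu$, the truncated Riesz and Wolff potentials on $X$ are
$$
{\bf I}^R_\beta(\nu)(x)=\int_0^R \frac{t^\beta\nu(B_t(x))}{\mm(B_t(x))}\frac{dt}{t},\qquad
{\bf W}^R_{\beta,p}(\nu)(x)=\int_0^R \left[\frac{t^{\beta p}\nu(B_t(x))}{\mm(B_t(x))}\right]^{\frac1{p-1}}\frac{dt}{t}.
$$

In $\RR^n$, Kilpel\"ainen and Mal\'y \cite{KM} bounded solutions of \eqref{plap} by ${\bf W}_{1,p}$. It is now also known that $|\nabla u|^{p-1}$ is bounded by ${\bf I}_1(|\mu|)$ plus a local average. This is due to Mingione \cite{M} for nonlinear equations of quadratic growth, to Duzaar and Mingione \cite{DM2} for $2-1/n<p<2$, and to Kuusi and Mingione \cite{KM2} for $p>2$, after the Wolff potential bound of \cite{DM1}. The range $p\le 2-1/n$ was reached by Nguyen and Phuc \cite{NP1,NP2} and by Dong and Zhu \cite{DZ}. The universal estimates of \cite{KM1,NP3} interpolate between the bounds for $u$ and for $\nabla u$. For growth that is not of power type, see \cite{Ba1} (superquadratic), \cite{LZ} (subquadratic) and \cite{Ba2} (double phase).

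On the geometric side, the Cheng--Yau estimate \cite{CY} bounds the gradient of a harmonic function in terms of a lower Ricci bound alone. For the Poisson equation it leads to bounds by potentials; see \cite{CJKS}. Kotschwar and Ni \cite{KN} extended the Cheng--Yau estimate to $p$-harmonic functions under a sectional curvature bound, and Wang and Zhang \cite{WZ} did so under a Ricci bound. On RCD spaces, Benatti and Violo \cite{BV} proved Lipschitz regularity for a range of $p$ and sufficiently integrable data. Schulz and Violo \cite{SV} treated all $p$ and more general operators.

It is natural to ask whether the Riesz potential bound for \eqref{plap} also needs nothing more than a lower Ricci bound. To our knowledge this has been open for every $p\ne2$, even on smooth manifolds. The proofs quoted above for $p\neq2$ rest on the decay of the oscillation of $\nabla w$, where $w$ solves the homogeneous equation. However, De Philippis and N\'u\~nez-Zimbr\'on \cite{DN} showed that even a lower bound on the sectional curvature gives no modulus of continuity for gradients of harmonic functions.

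We answer the question affirmatively, for all $1<p<\infty$ and in fact for all $g$ satisfying \eqref{gcond}. We have not found the latter statement in the literature even for $X=\RR^n$.

Our starting point is the idea behind the work of Nguyen and Phuc \cite{NP3}. If $\nabla u$ is compared with $\nabla w$ in $L^\ka$ for a sufficiently small $\ka<1$, then the error is linear in $\mu$ however singular the equation is, and such weak averages are still enough to bound maximal functions of $\nabla u$. We combine this with a one-sided substitute for oscillation decay, in which only the part of $|\nabla u|$ above a level $\la$ is measured. Raising a level from one scale to the next goes back to \cite{KM}, and was done for gradients in \cite{M,DM3}. Here the level is also allowed to go down, and its decrease pays for the error that the degeneracy of the equation causes in the comparison estimate. This can be seen as a quantitative form of the classical alternative between degenerate and nondegenerate scales \cite{Uh,DiB}.

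We now fix some notation. Put $G(t)=\int_0^tg$ and
\begin{equation}\label{consts}
p_0=1+\frac1\La,\qquad \ka=\frac1{4(\La+1)},\qquad R_*=\min\Big\{K^{-1/2},\ \frac14\diam X\Big\}.
\end{equation}
Radii are always finite, and integrals over subsets of $X$ are taken with respect to $\mm$ unless another measure is shown. For a ball $B$ we write
$$\|f\|_{\ka,B}=\left(\fint_B|f|^\ka\right)^{1/\ka},\qquad P_B(E)=\frac{\mm(E\cap B)}{\mm(B)},$$
and $kB$ is the concentric ball with $k$ times the radius. Unless stated otherwise, {\it all constants, including those implicit in $\lesssim$, depend only on $N$ and $\La$}.

Let $W^{1,G}_{\rm loc}(\Om)$ be the set of $u\in W^{1,p_0}_{\rm loc}(\Om)$ with $G(|\nabla u|)\in L^1_{\rm loc}(\Om)$. Such a function is a {\it weak solution} of \eqref{eq} if $\int\langle A(\nabla u),\nabla\varphi\rangle=\int\varphi\,d\mu$ for all $\varphi\in{\rm Lip}_c(\Om)$. Since solutions with measure data need not have finite energy, we admit limits of approximations, following \cite{BG}. An a.e.\ finite function $u$ is called a {\it solution} if there are weak solutions $u_j$ with data $\mu_j\rightharpoonup\mu$ such that
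\begin{itemize}
\item $u_j\to u$ a.e., and $\nabla u_j$ converges a.e.\ to a vector field, denoted by $\nabla u$;
\item $g(|\nabla u_j|)\to g(|\nabla u|)$ in $L^1_{\rm loc}(\Om)$;
\item $\limsup_j|\mu_j|(F)\le|\mu|(F)$ for every compact $F\subset\Om$.
\end{itemize}
Every weak solution is a solution. Finally, $w\in W^{1,G}_{\rm loc}(\Om)$ is {\it $A$-harmonic in a ball $B\Subset\Om$} if it minimizes $\int_BG(|\nabla w|)$ among the functions in $W^{1,G}_{\rm loc}(\Om)$ that agree with it a.e.\ outside $B$.

Apart from volume doubling and the Poincar\'e inequality, curvature enters only through the following lemma, which is proved in Section \ref{sec-hom}.

\begin{lemma}\label{hom}
Let $w$ be $A$-harmonic in a ball $B$ of radius $r\le R_*$. Then
\begin{equation}\label{homlip}
\|\nabla w\|_{L^\infty(\frac12B)}\lesssim\|\nabla w\|_{\ka,B}.
\end{equation}
Moreover, there are $C,c>0$ such that if $\la>0$ and $d:=\|(|\nabla w|-\la)_+\|_{\ka,B}\le\la$, then
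\begin{equation}\label{homlevel}
\|\nabla w\|_{L^\infty(\frac18B)}\le \la+C\,(d+Kr^2\la)-c\fint_{\frac18B}(\la-|\nabla w|)_+ .
\end{equation}
\end{lemma}

Our main result is the following.

\begin{theorem}\label{main}
Under \eqref{gcond}, let $u$ be a solution of \eqref{eq}, and let $B_R(x)\subset\Om$ with $R\le R_*$. If ${\bf I}_1^R(|\mu|)(x)<\infty$, then there is a number $|\nabla u|(x)\ge0$ such that
\begin{equation}\label{lebesgue}
\lim_{r\to0}\fint_{B_r(x)}\big|g(|\nabla u|)-g(|\nabla u|(x))\big|=0,
\end{equation}
and
\begin{equation}\label{mainest}
g(|\nabla u|(x))\lesssim {\bf I}_1^R(|\mu|)(x)+\fint_{B_R(x)}g(|\nabla u|).
\end{equation}
The last term may be replaced by $g\big(R^{-1}\|u\|_{\ka,B_R(x)}\big)$.
\end{theorem}

No lower bound on the volume or on the injectivity radius is involved. If $K=0$, $\Om=X$ is noncompact, and $\liminf_{R\to\infty}\fint_{B_R(x)}|\nabla u|^{p-1}=0$, then for \eqref{plap} we obtain
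$$|\nabla u|^{p-1}(x)\le C(N,p)\int_0^\infty\frac{|\mu|(B_t(x))}{\mm(B_t(x))}\,dt .$$
The two sides are comparable when $u$ is the fundamental solution in $\RR^n$.

The next theorem carries the universal estimates of order $\alpha\in[0,1]$ in \cite{KM1,NP3} over to the present setting.

\begin{theorem}\label{universal}
Under \eqref{gcond}, let $u$ be a solution of \eqref{eq}, and let $B_{2R}(x_0)\subset\Om$ with $R\le R_*$. Let $x,y\in B_{R/64}(x_0)$ and $\ell=\dd(x,y)>0$. Then
\begin{equation}\label{osc}
|u(x)-u(y)|\lesssim\sum_{z\in\{x,y\}}\int_0^\ell g^{-1}\left(\int_r^R\frac{|\mu|(B_t(z))}{\mm(B_t(z))}\,dt\right)dr+\frac\ell R\,\|u\|_{\ka,B_{2R}(x_0)}.
\end{equation}
Here $u(x)$ and $u(y)$ are approximate limits, which exist if the right-hand side is finite. In particular, for \eqref{plap} we have, uniformly in $\alpha\in[0,1]$,
\begin{equation}\label{oscp}
|u(x)-u(y)|\lesssim\big[{\bf P}_\alpha(x)+{\bf P}_\alpha(y)\big]\,\ell^\alpha+\Big(\frac\ell R\Big)^\alpha\|u\|_{\ka,B_{2R}(x_0)},
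\end{equation}
where ${\bf P}_\alpha=\big[{\bf I}^R_{p-\alpha(p-1)}(|\mu|)\big]^{\frac1{p-1}}$ if $p\le2$, and ${\bf P}_\alpha={\bf W}^{2R}_{1-\alpha(p-1)/p,\,p}(|\mu|)$ if $p>2$.
\end{theorem}

In $\RR^n$, locally uniform decay of the Riesz potential makes $\nabla u$ continuous. This cannot be true here. By \cite{DN}, on a convex surface with a dense set of vertices the gradient of a harmonic function vanishes at every vertex. Upper semicontinuity does survive.

\begin{theorem}\label{stein}
Under \eqref{gcond}, let $u$ be a solution of \eqref{eq}, and suppose that ${\bf I}_1^\rho(|\mu|)\to0$ locally uniformly in $\Om$ as $\rho\to0$. Then $u$ is locally Lipschitz, \eqref{lebesgue} holds at every point, and $x\mapsto|\nabla u|(x)$ is upper semicontinuous. The hypothesis is satisfied if $\mu=f\mm$ with $f$ locally in the Lorentz space $L^{N,1}$.
\end{theorem}

\section{Gradient bounds for the homogeneous equation}\label{sec-hom}

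We first collect the standard facts that will be used. Set $a(t)=g(t)/t$. By \eqref{gcond}, for $k,t>0$,
\begin{equation}\label{growth}
\min\{k^\La,k^{1/\La}\}\le \frac{g(kt)}{g(t)}\le\max\{k^\La,k^{1/\La}\},\qquad G(t)\le tg(t)\le(\La+1)G(t).
\end{equation}
This gives Young's inequality $g(s)t\le\ep G(s)+C_\ep G(t)$. Since $DA(\xi)\ge\La^{-1}a(|\xi|)\,{\rm Id}$, integration along the segment from $\zeta$ to $\xi$ gives
\begin{align}
\langle A(\xi)-A(\zeta),\xi-\zeta\rangle&\gtrsim a(|\xi|+|\xi-\zeta|)\,|\xi-\zeta|^2,\label{mono}\\
G(|\xi|)-G(|\zeta|)-\langle A(\zeta),\xi-\zeta\rangle&\gtrsim a(|\xi|+|\xi-\zeta|)\,|\xi-\zeta|^2.\label{convex}
\end{align}

Given $r,\la>0$, we may replace $\dd$, $K$, $u$, $g$, $\mu$ by $\dd/r$, $Kr^2$, $u/(r\la)$, $g(\la\,\cdot)/g(\la)$, $r\mu/g(\la)$. This preserves \eqref{eq} and \eqref{gcond}. We refer to it as {\it normalizing} to $r=\la=g(1)=1$.

The space $X$ is proper and geodesic. Gradients of Sobolev functions are sections of a measurable bundle of Euclidean spaces. They do not depend on the Sobolev exponent, and they obey the usual locality, product and chain rules \cite{Ch,GH,Gi}. For $\rho\le r\le4R_*$, the Bishop--Gromov inequality gives $\mm(B_r(x))\lesssim(r/\rho)^N\mm(B_\rho(x))$. By \cite{Ra,HK}, there is $\chi=\chi(N)>1$ such that
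$$\left(\fint_{B_r}\Big|f-\fint_{B_r}f\Big|^\chi\right)^{1/\chi}\lesssim r\fint_{B_r}|\nabla f|,\qquad r\le 4R_*.$$
Hence, if $B$ has radius $r\le R_*$, then
\begin{equation}\label{sob}
\left(\fint_B|f|^\chi\right)^{1/\chi}\lesssim r\fint_B|\nabla f|\qquad\text{if } P_B(f=0)\ge\tfrac12,\ \text{ or if $f=0$ a.e.\ outside $B$}.
\end{equation}
In the second case $f$ is a Sobolev function on $X$, and one uses that $3B\setminus B$ contains a ball of radius $r$.

Let $f\in W^{1,G}_{\rm loc}(X)$ be bounded and compactly supported. Then there are Lipschitz functions $f_k$, supported in any given neighborhood of $\supp f$, with
\begin{equation}\label{dense}
\sup|f_k|\le\|f\|_{L^\infty},\qquad\int G(|\nabla f_k-\nabla f|)\to0 .
\end{equation}
This is the usual Lipschitz truncation. For large $k$, the function $f$ is $Ck$-Lipschitz outside the set $E_k$ where the local maximal function of $|\nabla f|$ exceeds $k$, and
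$G(k)\mm(E_k)\le C\int_{\{|\nabla f|>k/2\}}G(|\nabla f|)\to0$.
One then extends $f$ from $X\setminus E_k$, truncates, and multiplies by a cutoff function. By \eqref{dense}, a weak solution of \eqref{eq} satisfies
\begin{equation}\label{test}
\left|\int\langle A(\nabla u),\nabla\varphi\rangle\right|\le\|\varphi\|_{L^\infty}\,|\mu|(\supp\varphi)
\end{equation}
for all bounded $\varphi\in W^{1,G}_{\rm loc}(\Om)$ with compact support in $\Om$.

Doubling and the Poincar\'e inequality also yield Moser's estimates. See \cite[Theorems 8.17 and 8.18]{GT} for $\RR^n$, and \cite{BM} and \cite[Chapter 8]{BB} for the theory on metric spaces.

\begin{lemma}\label{moser}
Let $B$ have radius $r\le R_*$, and let $\mathcal A$ be a measurable field of symmetric maps with eigenvalues in $[\La^{-1},\La]$. Let $z\in W^{1,2}_{\rm loc}(B)$, and let $M\ge0$ and $\ep>0$ be constants.
\begin{itemize}
\item[\rm(i)] If $-\dv(\mathcal A\nabla z)\le(\La+1)r^{-2}z_++M$, then $z\le C_\ep(\|z_+\|_{\ep,B}+Mr^2)$ a.e.\ in $\frac12B$.
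\item[\rm(ii)] If $z\ge0$ and $-\dv(\mathcal A\nabla z)\ge-M$, then $\fint_{\frac12B}z\lesssim z+Mr^2$ a.e.\ in $\frac12B$.
\end{itemize}
\end{lemma}

The lower order terms can be removed by adding a real variable $t$. Indeed, on $B\times(-r,r)$ the function $(z_++Mr^2)\exp(t\sqrt{\La+1}/r)$ is a subsolution in case (i), and $z+M(r^2-t^2)$ is a nonnegative supersolution in case (ii).

Finally, we need three second order facts. Here $D(\Delta)$ is the domain of the Laplacian in $L^2(X)$.
\begin{itemize}
\item[(R1)] The heat semigroup $e^{t\Delta}$ is symmetric and Markovian, and $|\nabla e^{t\Delta}f|\le e^{Kt}e^{t\Delta}|\nabla f|$ for $f\in W^{1,2}(X)$; see \cite{Sa}.
\item[(R2)] If $F\subset U$, with $F$ compact and $U$ open, there is $\eta\in{\rm Lip}_c(U)\cap D(\Delta)$ such that $0\le\eta\le1$, $\eta=1$ on $F$, and $\Delta\eta\in L^\infty$; see \cite{AMS,MN}. We call $\eta$ a good cutoff function.
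\item[(R3)] Each $f\in D(\Delta)$ has a Hessian, linear in $f$, with $\|\Hess f\|_{L^2}^2\le\|\Delta f\|^2_{L^2}+K\|\nabla f\|_{L^2}^2$. The function $s=|\nabla f|$ lies in $W^{1,2}(X)$ and satisfies $|\nabla s|\le|\Hess f|$ and $s\nabla s=\Hess f(\nabla f,\cdot)$. For $f$ in a class of Lipschitz test functions that is dense in $D(\Delta)$ for the graph norm, and for all compactly supported $0\le h\in W^{1,2}\cap L^\infty$, Bochner's inequality holds:
\begin{equation}\label{bochner}
\int h|\Hess f|^2+\Hess f(\nabla f,\nabla h)\le\int\Delta f\,\big(h\Delta f+\langle\nabla h,\nabla f\rangle\big)+Kh|\nabla f|^2 .
\end{equation}
See \cite{Sa}, \cite[Section 3.3]{Gi} and \cite{DGP}.
\end{itemize}

We call $g$ {\it regular} if, in addition to \eqref{gcond}, the function $a$ is constant near $0$ and near $\infty$. As in \cite{BV,SV}, we first show that solutions of a regularized equation have a square integrable Laplacian, and then apply \eqref{bochner}. For the first step we give a direct argument based on the resolvent.

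\begin{lemma}\label{laplace}
Let $g$ be regular, and let $w\in W^{1,2}_{\rm loc}(B)$ solve $\dv(A(\nabla w))=0$ weakly in $B$. Then $\eta w\in D(\Delta)$ for every good cutoff function $\eta$ supported in $B$.
\end{lemma}

\begin{proof}
In this proof, constants may depend on everything except the small parameter $t>0$. Since $g'$ lies between two positive constants, we can write $G(s)=cs^2/2+\Psi(s)$, where $c>0$, $\Psi$ is convex, and $0\le\Psi'(s)\le Cs$.

Take $f\in W^{1,2}(X)$ equal to $w$ near $\supp\eta$, and set
$$s=|\nabla f|,\qquad J_t=(1-t\Delta)^{-1}=\int_0^\infty e^{-\tau}e^{t\tau\Delta}\,d\tau,\qquad f_t=J_tf,\qquad y_t=\|\eta\Delta f_t\|_{L^2}.$$
Note that $f-f_t=-t\Delta f_t$. Testing the equation with $\eta^2(f-f_t)$ gives
$$c\int\eta^2\langle\nabla f,\nabla f-\nabla f_t\rangle+\int\eta^2\Psi'(s)(s-|\nabla f_t|)\le\int\eta^2\langle A(\nabla f),\nabla f-\nabla f_t\rangle\le Cty_t .$$
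By (R1), $|\nabla f_t|\le J_ts+\varrho_t$ with $\|\varrho_t\|_{L^2}\le Ct$. Convexity and Jensen's inequality give
$$\Psi'(s)(s-J_ts)\ge\Psi(s)-\Psi(J_ts)\ge\Psi(s)-J_t(\Psi(s)).$$
Since $J_t$ is symmetric and $|\eta^2-J_t(\eta^2)|\le t\|\Delta(\eta^2)\|_{L^\infty}$, it follows that
$$\int\eta^2\Psi'(s)(s-|\nabla f_t|)\ge\int\Psi(s)\big(\eta^2-J_t(\eta^2)\big)-Ct\ge-Ct .$$
Therefore
$$ty_t^2=\int\big\langle\nabla f_t,\nabla(\eta^2(f-f_t))\big\rangle\le\int\eta^2\langle\nabla f,\nabla f-\nabla f_t\rangle+Cty_t\le Ct(1+y_t),$$
so $y_t\le C$. As $f_t\to f$ in $W^{1,2}(X)$, the function $w$ has an $L^2$ Laplacian in the interior of $\{\eta=1\}$. Since $\eta$ is arbitrary, $\Delta w\in L^2_{\rm loc}(B)$, and the lemma follows from the product rule.
\end{proof}

The next lemma is the counterpart of Uhlenbeck's subsolution property \cite{Uh}.

\begin{lemma}\label{subsol}
In the situation of Lemma \ref{laplace}, the function $H=G(|\nabla w|)$ belongs to $W^{1,2}_{\rm loc}(B)$ and satisfies
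$$-\dv(\mathcal A\nabla H)\le(\La+1)KH\quad\text{in }B$$
for some field $\mathcal A$ as in Lemma \ref{moser}.
\end{lemma}

\begin{proof}
Fix an open set $U\Subset B$ and a function $f\in D(\Delta)$ equal to $w$ in $U$. Let $s=|\nabla f|$. By (R3) and the product rule, the equation becomes
\begin{equation}\label{nondiv}
a(s)\Delta f+a'(s)\langle\nabla s,\nabla f\rangle=0\quad\text{a.e.\ in }U.
\end{equation}
Let $0\le\varphi\in{\rm Lip}_c(U)$, and let $0\le\zeta\in C^1[0,\infty)$ be such that $\zeta(t)$ and $(1+t)\zeta'(t)$ are bounded. We claim that $h=\varphi\,\zeta(s)$ satisfies
\begin{equation}\label{bochner2}
\int h|\nabla s|^2+s\langle\nabla s,\nabla h\rangle\le\int\Delta f\,\big(h\Delta f+\langle\nabla h,\nabla f\rangle\big)+Khs^2 .
\end{equation}
Take test functions $f_k\to f$ in $D(\Delta)$, put $s_k=|\nabla f_k|$, and apply \eqref{bochner} to $f_k$ and $\varphi\,\zeta(s_k)$. Along a subsequence, $\nabla f_k$, $\Delta f_k$ and $\Hess f_k$ converge a.e.\ and are dominated in $L^2$. By (R3), $\nabla s_k\to\nabla s$ a.e.\ on $\{s>0\}$. The only terms containing $\nabla s_k$ are
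$$\varphi\,\zeta'(s_k)s_k|\nabla s_k|^2\qquad\text{and}\qquad\varphi\,\zeta'(s_k)\langle\nabla s_k,\nabla f_k\rangle\Delta f_k .$$
They are dominated in $L^1$, and they tend to $0$ a.e.\ on $\{s=0\}$. So we may pass to the limit, and \eqref{bochner2} follows from $|\nabla s|\le|\Hess f|$.

We first use \eqref{bochner2} to show that $s$ is locally bounded. Let $a$ be constant on $[T,\infty)$, where $T>0$. By \eqref{nondiv}, $\Delta f=0$ a.e.\ in $U\cap\{s>T\}$. Choose a smooth convex function $\phi$ with $\phi=T+1$ on $[0,T]$ and $\phi(t)=t$ for $t\ge T+2$. With $\zeta(t)=\phi'(t)/t$, inequality \eqref{bochner2} gives
$$\int\langle\nabla\phi(s),\nabla\varphi\rangle\le\int\big\langle\nabla s,\nabla(\varphi\,\phi'(s))\big\rangle\le K\int\varphi\,\phi'(s)s\le K\int\varphi\,\phi(s).$$
By Lemma \ref{moser}(i), $s\le\phi(s)$ is locally bounded in $U$. Hence $H\in W^{1,2}_{\rm loc}(U)$.

Now take $\zeta=a$. By \eqref{nondiv}, $h\Delta f+\langle\nabla h,\nabla f\rangle=a(s)\langle\nabla\varphi,\nabla f\rangle$. Using \eqref{nondiv} once more, we can rewrite \eqref{bochner2} as
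$$\int\varphi\,g'(s)|\nabla s|^2+g(s)\langle\nabla s,\nabla\varphi\rangle+a'(s)\langle\nabla s,\nabla f\rangle\langle\nabla\varphi,\nabla f\rangle\le K\int\varphi\,s\,g(s).$$
The first term is nonnegative. The other two add up to $\langle\mathcal A\nabla H,\nabla\varphi\rangle$, where
$$\mathcal A={\rm Id}+\frac{a'(s)}{s\,a(s)}\,\nabla f\otimes\nabla f\qquad(\mathcal A={\rm Id}\text{ on }\{s=0\}).$$
The eigenvalues of $\mathcal A$ are among $1$ and $sg'(s)/g(s)$. We conclude by \eqref{gcond} and \eqref{growth}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{hom}]
Normalize to $r=\la=g(1)=1$, so that $K\le1$. We show that $d\le1$ implies both \eqref{homlevel} and $|\nabla w|\lesssim1$ in $\frac12B$. The latter gives \eqref{homlip}, since $d\le\la$ whenever $\la\ge\|\nabla w\|_{\ka,B}$.

Suppose first that $g$ is regular, and assume only $d\le2$. Let $s=|\nabla w|$ and $H=G(s)$. For $\ep=\ka/(\La+1)$ we have $H^\ep\le1+s^\ka$. Thus Lemmas \ref{subsol} and \ref{moser}(i) give $H\lesssim1$, and hence $s\lesssim1$, in $\frac12B$. In $\frac12B$ we then have
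$$-\dv(\mathcal A\nabla H)\le CK,\qquad(H-G(1))_+\lesssim(s-1)_+ .$$
A second application of Lemma \ref{moser}(i) gives
$$H\le H_0:=G(1)+C(d+K)\quad\text{in }\tfrac14B .$$
By the convexity of $G$, the function $z=H_0-H$ satisfies $z\ge G(1)(1-s)_+$ in $\frac14B$. Also $G(1)\ge1/(\La+1)$. Lemma \ref{moser}(ii) therefore yields
$$H\le G(1)+C(d+K)-c\fint_{\frac18B}(1-s)_+\quad\text{in }\tfrac18B .$$
Since $s-1\le G(s)-G(1)$, this proves \eqref{homlevel}.

For general $g$ we approximate. By truncation and \eqref{dense}, there are Lipschitz functions $f_k$ with $\int_BG(|\nabla f_k-\nabla w|)\to0$. Let $j_k\ge k$ be a bound for $|\nabla f_k|$. Choose a positive function $\phi_k\in C^1[0,\infty)$ that is constant near $0$ and near $\infty$, equals $t$ on $[1/j_k,j_k]$, and satisfies $0\le t\phi_k'\le\phi_k$. Put $a_k=a\circ\phi_k$ and $g_k(t)=ta_k(t)$. Then $g_k$ is regular, $g_k(1)=1$, and \eqref{gcond} holds with the same $\La$. Its primitive satisfies $|G_k-G|\le1/k$ on $[0,j_k]$.

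Let $w_k$ minimize $\int_BG_k(|\nabla w_k|)$ among the $W^{1,2}_{\rm loc}$ functions equal to $f_k$ outside $B$. Then
$$\int_BG_k(|\nabla w_k|)\le\int_BG_k(|\nabla f_k|)\longrightarrow\int_BG(|\nabla w|).$$
So $\nabla w_k$ is bounded in $L^{p_0}(B)$. Along a subsequence, $w_k-f_k$ converges weakly in $W^{1,p_0}(X)$ to some $\psi$ that vanishes outside $B$. For fixed $T$, the convex function $G^T(t)=\int_0^tg(\min\{\tau,T\})\,d\tau$ satisfies $G^T\le G_k+1/k$ for $k\ge T$. Using lower semicontinuity, letting $T\to\infty$, and then using the minimality of $w$, we get
$$\liminf_k\int_BG_k(|\nabla w_k|)\ge\int_BG(|\nabla w+\nabla\psi|)\ge\int_BG(|\nabla w|).$$
By \eqref{convex} and the equation for $w_k$, it follows that
$$\int_Ba_k(|\nabla f_k|+|\nabla f_k-\nabla w_k|)\,|\nabla f_k-\nabla w_k|^2\lesssim\int_BG_k(|\nabla f_k|)-G_k(|\nabla w_k|)\longrightarrow0 .$$
Both gradients are bounded in $L^{p_0}(B)$, and $a_k=a$ on $[1/k,k]$. Hence $\nabla w_k\to\nabla w$ in measure, and so in $L^1(B)$. For large $k$ the regular case applies to $w_k$, and its conclusions pass to the limit.
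\end{proof}

\section{Poincar\'e type and comparison inequalities}

From now on we write $T_k(t)=\max\{-k,\min\{t,k\}\}$ and, for a ball $B$ of radius $r$,
$$\mathcal D(B)=\frac{r\,|\mu|(\overline B)}{\mm(B)}.$$
We also fix the constant $L=2^\La+2$. By doubling,
\begin{equation}\label{Dint}
\mathcal D(B_r(x))\lesssim\int_r^{2r}\frac{|\mu|(B_t(x))}{\mm(B_t(x))}\,dt .
\end{equation}
The first lemma is proved by the truncation method of \cite{BG,B6}.

\begin{lemma}\label{trunc}
Let $u$ be a solution of \eqref{eq}, and let $B$ have radius $r\le R_*$, with $2B\Subset\Om$. Suppose that $\la>0$ satisfies
$$\fint_{2B}g(|\nabla u|)+\mathcal D(2B)\le2L\,g(\la).$$
Then there are $c_B\in\RR$ and $\sigma=\sigma(N,\La)>0$ such that
\begin{align}
\fint_BG(|\nabla u|)\,\one_{\{|u-c|<kr\la\}}&\lesssim k\,G(\la)&&\text{for all }c\in\RR,\ k>0,\label{tr-a}\\
P_B\big(|u-c_B|>kr\la\big)&\lesssim k^{-1/\La}&&\text{for all }k\ge1,\label{tr-b}\\
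\fint_Bg(|\nabla u|)^{1+\sigma}&\lesssim g(\la)^{1+\sigma}.\label{tr-c}
\end{align}
\end{lemma}

\begin{proof}
Normalize to $r=\la=g(1)=1$. Suppose first that $u$ is a weak solution, and allow $3L$ in place of $2L$. Inequality \eqref{tr-a} follows from \eqref{test} with $\varphi=\eta\,T_k(u-c)$, where $\eta$ is a Lipschitz cutoff function between $B$ and $2B$.

Let $c_B$ be a median of $u$ in $B$, and let $z=G(T_k((u-c_B)_\pm))$. By \eqref{sob}, Young's inequality and \eqref{tr-a},
$$\left(\fint_Bz^\chi\right)^{1/\chi}\le C\fint_B|\nabla z|\le\frac12\fint_Bz+Ck .$$
Hence $P_B(|u-c_B|\ge k)\lesssim (k/G(k))^\chi\lesssim g(k)^{-\chi}$, which implies \eqref{tr-b}.

Next, define $\ep\in(0,1)$ by $\ep(1+\La\chi)=(\chi-1)/\La$. For $t\ge1$ and $k=t^{1-\ep}$, \eqref{growth} gives
$$g(k)^{-\chi}\le t^{\ep\La\chi}g(t)^{-\chi}\le t^{-\ep}g(t)^{-1}.$$
Therefore
$$P_B(|\nabla u|>t)\lesssim g(k)^{-\chi}+\frac k{G(t)}\lesssim t^{-\ep}g(t)^{-1}\le g(t)^{-1-\ep/\La}.$$
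This proves \eqref{tr-c} with $\sigma=\ep/(2\La)$.

For a general solution, the above applies to $u_j$ for large $j$. The medians of the $u_j$ stay bounded, and the three inequalities pass to the limit by Fatou's lemma.
\end{proof}

\begin{corollary}\label{cacc}
If $u$ is a solution of \eqref{eq}, $B_R=B_R(x)\Subset\Om$ and $R\le R_*$, then
$$\fint_{B_{R/4}}g(|\nabla u|)\lesssim g\big(R^{-1}\|u\|_{\ka,B_R}\big)+\mathcal D(B_R).$$
\end{corollary}

\begin{proof}
We claim that, for every $\ep>0$ and every ball $B$ of radius $r\le R_*$ with $2B\Subset\Om$,
\begin{equation}\label{epscacc}
\fint_Bg(|\nabla u|)\le\ep\left(\fint_{2B}g(|\nabla u|)+\mathcal D(2B)\right)+C_\ep\,g\big(r^{-1}\|u\|_{\ka,B}\big).
\end{equation}
We may assume that the large bracket is positive. Write it as $g(\la)$, normalize, and put $b=\|u\|_{\ka,B}$. By \eqref{tr-c} and \eqref{tr-a}, for all $t,k>0$,
$$\fint_Bg(|\nabla u|)\le g(t)+CP_B(|\nabla u|>t)^{\frac\sigma{1+\sigma}}\le g(t)+C\left[\Big(\frac bk\Big)^\ka+\frac k{G(t)}\right]^{\frac\sigma{1+\sigma}}.$$
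Choosing first $t$ and then $k$ small, we see that this is at most $\ep$ if $b\le b_0(\ep,N,\La)$. If $b>b_0$, the left-hand side is at most $C\le C_\ep g(b)$. This proves \eqref{epscacc}.

We finish with a standard absorption argument. Let $\beta=\La(1+N/\ka)$ and
$$S=\sup\left\{\Big(\frac\rho R\Big)^\beta\fint_{B_\rho(y)}g(|\nabla u|):\ \dd(x,y)+4\rho\le R\right\}.$$
Then $S<\infty$, because $\beta\ge N$. Any competing ball $B_\rho(y)$ is covered by $C(N)$ balls $B_{\rho/4}(z)$ with $z\in B_\rho(y)$, and their doubles are again competitors. By \eqref{epscacc}, \eqref{growth} and the Bishop--Gromov inequality,
$$S\le C\ep S+C_\ep\big[g\big(R^{-1}\|u\|_{\ka,B_R}\big)+\mathcal D(B_R)\big].$$
It remains to take $\ep$ small.
\end{proof}

We turn to the comparison estimate. Let $u$ be a weak solution, and let $B$ have radius $r\le R_*$, with $2B\Subset\Om$. The direct method gives a function $w$ that is $A$-harmonic in $B$ and equals $u$ outside $B$. Put $v=u-w$.

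For the $p$-Laplacian with $p\le 2-1/n$, an $L^\ka$ estimate of $\nabla v$ is given in \cite{NP2} and \cite[Lemma 2.1]{NP3}. As in \cite{NP2}, we cut away the set where $|u-c_B|$ is large. The additional feature of the next lemma is that degeneracy costs only a term proportional to the fraction $\theta$ of the ball on which $\nabla u$ is small.

\begin{lemma}\label{comp}
With $u$, $w$, $v$ as above, let $\la>0$ satisfy
$$\fint_{2B}g(|\nabla u|)\le L\,g(\la),\qquad\delta:=\frac{\mathcal D(2B)}{g(\la)}\le1 ,$$
and let $\theta=P_B(|\nabla u|<\la/4)$. Then
\begin{equation}\label{comp1}
\|\nabla v\|_{\ka,B}\lesssim\la\,\big(\delta+\theta\,\delta^{1/\La}\big)
\end{equation}
and
\begin{equation}\label{comp2}
P_{\frac12B}\big(|\nabla v|>\la/8\big)\lesssim\delta .
\end{equation}
\end{lemma}

\begin{proof}
Normalize to $r=\la=g(1)=1$, and set
$$S=|\nabla u|+|\nabla v|,\qquad Q=a(S)|\nabla v|^2,\qquad\omega=\delta+\theta\delta^{1/\La},\qquad\gamma=\frac1{\La+1},$$
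with $Q=0$ where $S=0$. Note that $\gamma=4\ka\le1/2$ and $1-\gamma=1/p_0=\La\gamma$. Testing the equations for $u$ and $w$ with $T_k(v)$, and using \eqref{test} and \eqref{mono}, we get
\begin{equation}\label{energy}
\fint_BQ\,\one_{\{|v|<k\}}\lesssim k\delta,\qquad k>0 .
\end{equation}
If $\delta=0$ then $\nabla v=0$, so we assume $\delta>0$.

Fix $t\ge1$, and let
$$k=t\omega,\qquad h=t^{1/2},\qquad U=\{|u-c_B|<2h\},\qquad V=\{|v|<k\}.$$
Since $s^{p_0}\lesssim1+G(s)$, H\"older's inequality and \eqref{tr-a} give
\begin{equation}\label{gradU}
\fint_B|\nabla u|\,\one_U\lesssim h^{1-\gamma}.
\end{equation}
We estimate $\fint_B|\nabla v|\one_{U\cap V}$ by splitting $B$ into three sets. On each of them we use H\"older's inequality and \eqref{energy}.
\begin{itemize}
\item On $\{S<1/4\}$ we have $Q\ge S^{\La-1}|\nabla v|^2\ge|\nabla v|^{\La+1}$, and this set occupies a fraction at most $\theta$ of $B$. Its contribution is
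$$\lesssim\theta^{1-\gamma}(k\delta)^\gamma=k^\gamma(\theta\delta^{1/\La})^{1-\gamma}\le k\,t^{\gamma-1}.$$
\item On $\{S\ge1/4,\ |\nabla v|\ge|\nabla u|\}$ we have $Q\gtrsim|\nabla v|^{p_0}$. The contribution is
$$\lesssim(k\delta)^{1-\gamma}=k\,(\delta^\La/k)^\gamma\le k\,t^{-\gamma}.$$
\item On $\{S\ge1/4,\ |\nabla v|<|\nabla u|\}$ we have $|\nabla v|^2\lesssim Q|\nabla u|$. By \eqref{gradU}, the contribution is
$$\lesssim(k\delta h)^{1/2}\le k\,t^{-1/4}.$$
\end{itemize}
Altogether,
\begin{equation}\label{gradUV}
\fint_B|\nabla v|\,\one_{U\cap V}\lesssim k\,t^{-\gamma/2}.
\end{equation}

Let $\zeta=\min\{1,(2-|u-c_B|/h)_+\}$. By \eqref{gradU}, $\fint_B|\nabla\zeta|\lesssim t^{-\gamma/2}$. The function $\zeta\,T_k(v)$ vanishes outside $B$, so \eqref{sob} and \eqref{gradUV} give
$$k\,P_B\big(|v|\ge k,\ |u-c_B|\le h\big)\le\fint_B\zeta\,|T_k(v)|\lesssim k\,t^{-\gamma/2}.$$
By \eqref{tr-b}, $P_B(|u-c_B|>h)\lesssim h^{-1/\La}\le t^{-\gamma/2}$. Hence
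\begin{equation}\label{outside}
P_B\big(B\setminus(U\cap V)\big)\lesssim t^{-\gamma/2}.
\end{equation}
Combining \eqref{outside} with \eqref{gradUV} and Chebyshev's inequality, we obtain
$$P_B(|\nabla v|>t\omega)\lesssim t^{-2\ka}\qquad\text{for all }t\ge1 .$$
This proves \eqref{comp1}.

We now prove \eqref{comp2}. As $\ka\le1/\La$, we have $|\nabla u|^\ka\le1+g(|\nabla u|)$. So \eqref{comp1} and \eqref{homlip} give $|\nabla w|\lesssim1$ in $\frac12B$, and thus $S\lesssim1+|\nabla v|$ there. Where $S\le1$ we have $Q\ge|\nabla v|^{\La+1}$, and where $S>1$ we have $Q\ge|\nabla v|^2/S$. Consequently,
\begin{equation}\label{Qlower}
Q\gtrsim\min\{|\nabla v|^{\La+1},|\nabla v|\}\quad\text{in }\tfrac12B .
\end{equation}
We may assume that $\delta$ is small, since otherwise \eqref{comp2} is trivial. Then $\omega\le2\delta^{1/\La}$ is small too, and \eqref{outside} with $t=1/\omega$ shows that $P_{\frac12B}(|v|\ge1)\le1/2$.

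Let $z=(\min\{|v|,2\}-1)_+^{\La+1}$. Then $0\le z\le1$, and $z$ vanishes on at least half of $\frac12B$. By \eqref{Qlower} and Young's inequality,
$$|\nabla z|\le\ep z+C_\ep Q\,\one_{\{|v|<2\}}\quad\text{in }\tfrac12B .$$
Taking $\ep$ small and using \eqref{sob} and \eqref{energy}, we get
$$P_{\frac12B}(|v|\ge2)\le\fint_{\frac12B}z\lesssim\delta.$$
Finally, \eqref{Qlower} and \eqref{energy} give $P_{\frac12B}(|\nabla v|>1/8,\ |v|<2)\lesssim\delta$. This proves \eqref{comp2}.
\end{proof}

\section{Pointwise maximal function bounds}

Following \cite{KM1,NP3}, we obtain the main estimates from a bound for the truncated fractional maximal functions
$${\bf M}^R_\beta(f)(x)=\sup_{0<r\le R}r^\beta\fint_{B_r(x)}|f|,\qquad\beta\ge0 .$$

\begin{theorem}\label{maximal}
Let $u$ be a solution of \eqref{eq}, and let $B_R(x)\subset\Om$ with $R\le R_*$. Then for $0<r\le R$,
\begin{equation}\label{avg}
\fint_{B_r(x)}g(|\nabla u|)\lesssim\int_r^R\frac{|\mu|(B_t(x))}{\mm(B_t(x))}\,dt+\fint_{B_R(x)}g(|\nabla u|).
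\end{equation}
In particular, uniformly in $\beta\ge0$,
$${\bf M}^R_\beta\big(g(|\nabla u|)\big)(x)\lesssim{\bf I}^R_{1+\beta}(|\mu|)(x)+R^\beta\fint_{B_R(x)}g(|\nabla u|).$$
\end{theorem}

For a ball $B$ and a level $\la>0$, define
\begin{gather*}
F(B,\la)=\fint_B\frac{g(|\nabla u|)}{g(\la)},\qquad E(B,\la)=\left\|\Big(\frac{|\nabla u|}\la-1\Big)_+\right\|_{\ka,B},\\
\Theta(B,\la)=\fint_B\Big(1-\frac{2|\nabla u|}\la\Big)_+ .
\end{gather*}
Thus $E$ measures the excess of $|\nabla u|$ over $\la$, and $\Theta$ measures the degenerate part of $B$. With constants $C_1\ge1$, $0<c_1\le1/8$ and $0<\ep_0\le1/(16C_1)$ to be chosen, we set
$$\Phi(B,\la)=\log\la+C_1E(B,\la)+\frac{c_1}8\,\Theta(B,\la).$$
We call $\la$ {\it admissible for $B$} if $F(B,\la)<L$ and $E(B,\la)<\ep_0$. In that case every larger level is admissible too, and
\begin{equation}\label{Philog}
\log\la\le\Phi(B,\la)\le1+\log\la .
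\end{equation}
By \eqref{growth} we have $E^\ka\le F$, so $\la$ is admissible whenever $F(B,\la)<\ep_0^\ka$.

The next lemma takes the place of excess decay. It says that the level can be adjusted from one scale to the next so that $\Phi$ increases at most by a term linear in $\mu$ and a summable curvature term.

\begin{lemma}\label{step}
The constants $C_1,c_1,\ep_0$, and a further constant $\ep_1\in(0,1)$, can be chosen depending only on $N$ and $\La$ so that the following holds. Let $u$ be a solution of \eqref{eq}, let $B\Subset\Om$ have radius $\rho\le R_*$, and let $B'=\frac1{16}B$. Suppose that $\la$ is admissible for $B$ and that
$$\delta:=\frac{\mathcal D(B)}{g(\la)}<\ep_1,\qquad K\rho^2<\ep_1 .$$
Then there are $\vartheta\in[0,1]$ and a level $\la'\in[\frac78\la,\frac98\la]$, admissible for $B'$, such that
\begin{equation}\label{lyap}
\Phi(B',\la')\le\Phi(B,\la)-\frac{c_1}2\,\vartheta+C(\delta+K\rho^2)
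\end{equation}
and
\begin{equation}\label{twosided}
E(B',\la')\lesssim\delta^{1/\La},\qquad\fint_{B'}\Big(1-\frac{|\nabla u|}\la\Big)_+\le\vartheta+C\delta^{\ka/\La}.
\end{equation}
\end{lemma}

\begin{proof}
We may assume $\la=g(1)=1$. Write $E=E(B,1)$, $\Theta=\Theta(B,1)$ and
$$\omega=\delta+\Theta\,\delta^{1/\La}\le2\ep_1^{1/\La}.$$
The constants $C,C_1,C_2,c_1$ below do not depend on $\ep_0$ or $\ep_1$. We choose first $\ep_0$ and then $\ep_1$ small in terms of them.

Suppose first that $u$ is a weak solution. Let $w$ be $A$-harmonic in $\frac12B$ and equal to $u$ outside $\frac12B$, and let $v=u-w$. Since $P_{\frac12B}(|\nabla u|<1/4)\lesssim\Theta$, Lemma \ref{comp} and doubling give
\begin{equation}\label{vsmall}
\|\nabla v\|_{\ka,\frac12B}\lesssim\omega,\qquad P_{B'}(|\nabla v|>1/8)\lesssim\delta .
\end{equation}
Hence $\|(|\nabla w|-1)_+\|_{\ka,\frac12B}\le C(E+\omega)\le1$. By \eqref{homlevel}, there are $C_1\ge1$ and $c_1\in(0,1/8]$ such that, a.e.\ in $B'$,
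$$|\nabla w|\le\la':=1+C_1(E+\omega+K\rho^2)-c_1\vartheta,\qquad\text{where }\ \vartheta:=\fint_{B'}(1-|\nabla w|)_+ .$$
For small $\ep_0,\ep_1$ we have $7/8\le\la'\le9/8$.

In $B'$ we have $|\nabla u|\le\la'+|\nabla v|$. So \eqref{vsmall} gives
\begin{equation}\label{Enew}
E(B',\la')\le C_2\,\omega\le\ep_0/2 .
\end{equation}
By H\"older's inequality, \eqref{tr-c} and \eqref{vsmall},
\begin{equation}\label{Fnew}
F(B',\la')\le2^\La+CP_{B'}(|\nabla u|>2\la')^{\frac\sigma{1+\sigma}}\le2^\La+C\delta^{\frac\sigma{1+\sigma}}\le L-1 .
\end{equation}
Thus $\la'$ is admissible for $B'$. The bounds \eqref{twosided} follow from \eqref{Enew}, \eqref{vsmall} and the inequality $(1-|\nabla u|)_+\le(1-|\nabla w|)_++|\nabla v|^\ka$.

Next, by \eqref{vsmall} again,
\begin{align*}
\Theta(B',\la')&\le P_{B'}\big(|\nabla u|<\tfrac9{16}\big)\\
&\le P_{B'}\big(|\nabla w|<\tfrac34\big)+P_{B'}\big(|\nabla v|>\tfrac18\big)\le4\vartheta+C\delta .
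\end{align*}
Combining this with \eqref{Enew} and $\log\la'\le\la'-1$, we find
$$\Phi(B',\la')\le C_1E+C_1(1+C_2)\,\delta^{1/\La}\,\Theta-\frac{c_1}2\,\vartheta+C(\delta+K\rho^2).$$
This implies \eqref{lyap} once $C_1(1+C_2)\ep_1^{1/\La}\le c_1/8$.

Now let $u$ be a general solution. The quantities $F,E,\Theta$ are continuous under the convergence $u_j\to u$, jointly with the level, and $\limsup_j|\mu_j|(\overline B)\le|\mu|(\overline B)$. Since the hypotheses are strict inequalities, they hold for $u_j$ when $j$ is large. We take a convergent subsequence of the resulting pairs $(\la'_j,\vartheta_j)$ and pass to the limit in \eqref{lyap}, \eqref{twosided}, \eqref{Enew} and \eqref{Fnew}.
\end{proof}

To iterate the lemma we must keep the levels from becoming too small, so we impose a floor $\tau$. This plays the role of the exit time in \cite{KM2}. Let $\rho\le R_*$, $B_\rho(x)\Subset\Om$ and $\tau>0$, and set
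$$\rho_j=16^{-j}\rho,\qquad B^j=B_{\rho_j}(x),\qquad e_j=\frac{\mathcal D(B^j)}{g(\tau)}+K\rho_j^2 .$$
Suppose that $\la_0\ge\tau$ is admissible for $B^0$, and that $e_j<\ep_1$ for all $j<J$, where $J\le\infty$. For $j<J$, let $\la_j'$ and $\vartheta_j$ be given by Lemma \ref{step} for $B^j$ and $\la_j$, and define
\begin{equation}\label{levels}
\la_{j+1}=\max\{\la_j',\tau\}.
\end{equation}
By induction, $\la_j\ge\tau$ is admissible for $B^j$. Write $\Phi_j=\Phi(B^j,\la_j)$. If $\la_{j+1}=\tau$, then $\Phi_{j+1}\le1+\log\tau$ by \eqref{Philog}. Otherwise,
\begin{equation}\label{descent}
\Phi_{j+1}\le\Phi_j-\frac{c_1}2\,\vartheta_j+Ce_j .
\end{equation}
Consequently, for all integers $0\le i\le j\le J$,
\begin{equation}\label{iter}
\log\la_j\le\Phi_j\le\max\{\Phi_i,\,1+\log\tau\}+C\sum_{l=i}^{j-1}e_l .
\end{equation}

\begin{proof}[Proof of Theorem \ref{maximal}]
Let $\mathbf Q$ denote the right-hand side of \eqref{avg}. We may assume that $0<\mathbf Q<\infty$. Put $\rho=\ep_1R/2$, so that $\sum_jK\rho_j^2<\ep_1/2$. If $r>\rho$, then \eqref{avg} follows from doubling.

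Otherwise, choose $J$ with $\rho_{J+1}<r\le\rho_J$. By doubling and \eqref{Dint},
$$\fint_{B^0}g(|\nabla u|)+\sum_{j=0}^J\mathcal D(B^j)\lesssim\mathbf Q .$$
Define $\tau=\la_0$ by $g(\tau)=C_3\mathbf Q$, where $C_3=C_3(N,\La)$ is so large that $F(B^0,\tau)<\ep_0^\ka$ and $\sum_{j\le J}e_j<\ep_1$. Then \eqref{Philog} and \eqref{iter} with $i=0$ give $\la_J\lesssim\tau$. Since $\la_J$ is admissible for $B^J$,
$$\fint_{B_r(x)}g(|\nabla u|)\lesssim\fint_{B^J}g(|\nabla u|)\le L\,g(\la_J)\lesssim g(\tau)\lesssim\mathbf Q .$$
This is \eqref{avg}. Multiplying by $r^\beta$ and taking the supremum over $r$ gives the second assertion.
\end{proof}

Applying \eqref{avg} in $B_{R/8}(x)$ and Corollary \ref{cacc} in $B_{R/2}(x)$, we also obtain
\begin{equation}\label{avgu}
\fint_{B_r(x)}g(|\nabla u|)\lesssim\int_r^R\frac{|\mu|(B_t(x))}{\mm(B_t(x))}\,dt+g\big(R^{-1}\|u\|_{\ka,B_R(x)}\big),\qquad 0<r\le R/8 .
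\end{equation}

\section{Proof of Theorem \ref{main}}

\begin{proof}[Proof of Theorem \ref{main}]
Once \eqref{lebesgue} is known, the two estimates follow by letting $r\to0$ in \eqref{avg} and \eqref{avgu}. So it suffices to prove \eqref{lebesgue}.

Let $\tau>0$. Since ${\bf I}_1^R(|\mu|)(x)<\infty$, by \eqref{Dint} we can choose $\rho$ so small that $\sum_{j\ge0}e_j<\ep_1$. Take any $\la_0\ge\tau$ that is admissible for $B^0$, and construct the sequence \eqref{levels} with $J=\infty$. There are two cases.

{\it Case 1: for every $\tau>0$, we have $\la_i=\tau$ for infinitely many $i$.} Using \eqref{iter} with these $i$, we get $\limsup_j\la_j\le3\tau$. By admissibility and doubling,
$$\limsup_{r\to0}\fint_{B_r(x)}g(|\nabla u|)\lesssim g(\tau).$$
As $\tau$ is arbitrary, \eqref{lebesgue} holds with $|\nabla u|(x)=0$.

{\it Case 2: for some $\tau>0$, we have $\la_j>\tau$ for all large $j$.} Then \eqref{descent} holds for all large $j$. Since $\Phi_j\ge\log\tau$ and $\sum e_j<\infty$, the sequence $\Phi_j$ converges and $\vartheta_j\to0$. By \eqref{twosided},
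\begin{equation}\label{both}
E(B^{j+1},\la_{j+1})\to0,\qquad\fint_{B^{j+1}}\Big(1-\frac{|\nabla u|}{\la_j}\Big)_+\to0 .
\end{equation}
The last integral dominates $\Theta(B^{j+1},\la_{j+1})$, because $\la_{j+1}\le2\la_j$. Hence $\Phi_j-\log\la_j\to0$, and $\la_j$ converges to some $\la_\infty\in[\tau,\infty)$. Now \eqref{both} shows that
$$P_{B^j}\big(\big||\nabla u|-\la_\infty\big|>\ep\big)\to0\qquad\text{for every }\ep>0 .$$
By \eqref{tr-c}, the averages of $g(|\nabla u|)^{1+\sigma}$ over $B^j$, $j\ge1$, are bounded. Therefore $\fint_{B^j}|g(|\nabla u|)-g(\la_\infty)|\to0$. By doubling, \eqref{lebesgue} holds with $|\nabla u|(x)=\la_\infty$.
\end{proof}

\section{Proof of Theorems \ref{universal} and \ref{stein}}

\begin{proof}[Proof of Theorem \ref{universal}]
We may assume that the right-hand side of \eqref{osc} is finite and that $\|u\|_{\ka,B_{2R}(x_0)}>0$. For $z\in\{x,y\}$ put
$$\psi_z(t)=\frac{t\,|\mu|(B_t(z))}{\mm(B_t(z))},\qquad\la_z(r)=g^{-1}\left(\int_r^R\psi_z(t)\frac{dt}t\right)+\frac1R\,\|u\|_{\ka,B_{2R}(x_0)} .$$
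The function $\la_z$ is nonincreasing and integrable on $(0,\ell)$, so $r\la_z(r)\to0$ as $r\to0$.

Let $r\le2\ell$, and note that $2\ell<R/16$. By \eqref{avgu} and \eqref{Dint}, Lemma \ref{trunc} applies to $B_r(z)$ with $\la=C\la_z(r)$. It gives numbers $c_{z,r}$ such that
\begin{equation}\label{tails}
P_{B_r(z)}\big(|u-c_{z,r}|>kr\la_z(r)\big)\lesssim k^{-1/\La},\qquad k\ge1 .
\end{equation}
If $k$ is a large constant, the exceptional sets in \eqref{tails} for the radii $r$ and $r/2$ cannot cover $B_{r/2}(z)$. Hence
$$|c_{z,r}-c_{z,r/2}|\lesssim r\la_z(r/2)\lesssim\int_{r/4}^{r/2}\la_z(t)\,dt .$$
So $c_{z,r}$ converges along the radii $r=2^{1-j}\ell$. By \eqref{tails} and doubling, its limit is the approximate limit $u(z)$. Summing over these radii gives
$$|u(z)-c_{z,2\ell}|\lesssim\int_0^\ell\la_z(t)\,dt .$$
Both $B_{2\ell}(x)$ and $B_{2\ell}(y)$ contain $B_\ell(x)$, so in the same way
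$$|c_{x,2\ell}-c_{y,2\ell}|\lesssim\ell\,(\la_x(\ell)+\la_y(\ell)).$$
These bounds prove \eqref{osc}.

Now let $g(t)=t^{p-1}$, and let $Y_z$ be the term of the sum in \eqref{osc} that corresponds to $z$. If $p\le2$, Minkowski's inequality in $L^{1/(p-1)}(0,\ell)$ gives
$$Y_z^{p-1}\le\int_0^R\min\{t,\ell\}^{p-1}\psi_z(t)\frac{dt}t .$$
If $p>2$, a dyadic decomposition, doubling and the subadditivity of $s\mapsto s^{1/(p-1)}$ give
$$\left(\int_r^R\psi_z(t)\frac{dt}t\right)^{\frac1{p-1}}\lesssim\int_r^{2R}\psi_z(t)^{\frac1{p-1}}\frac{dt}t,$$
and hence
$$Y_z\lesssim\int_0^{2R}\min\{t,\ell\}\,\psi_z(t)^{\frac1{p-1}}\frac{dt}t .$$
In both cases the inequality $\min\{t,\ell\}\le\ell^\alpha t^{1-\alpha}$ yields $Y_z\lesssim\ell^\alpha{\bf P}_\alpha(z)$. This proves \eqref{oscp}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stein}]
By \eqref{tr-b}, $|u|^\ka$ is locally integrable. Thus \eqref{osc} shows that $u$ has a locally Lipschitz representative. By Theorem \ref{main}, \eqref{lebesgue} holds everywhere.

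To prove upper semicontinuity, fix $x\in\Om$ and let $\la_0=|\nabla u|(x)$. Below, $o(1)$ denotes a quantity that tends to $0$ as $\rho\to0$, uniformly in $y\in B_\rho(x)$. By \eqref{lebesgue} and doubling,
$$\fint_{B_\rho(y)}\big|g(|\nabla u|)-g(\la_0)\big|=o(1).$$
If $\la_0=0$, then \eqref{mainest} in $B_\rho(y)$ gives $|\nabla u|(y)=o(1)$. If $\la_0>0$, then
$$F(B_\rho(y),\la_0)=1+o(1),\qquad E(B_\rho(y),\la_0)+\Theta(B_\rho(y),\la_0)=o(1).$$
So for small $\rho$ we can construct the sequence \eqref{levels} at the point $y$, starting from $\la_0$, with $\tau=\la_0/3$. We have $\Phi_0=\log\la_0+o(1)$ and $1+\log\tau<\log\la_0$, while $\sum_je_j=o(1)$ by hypothesis. Hence \eqref{iter} gives $\sup_j\la_j\le\la_0+o(1)$. By \eqref{twosided}, $E(B^j,\la_j)\to0$ as $j\to\infty$. Together with \eqref{lebesgue} at $y$, this gives $|\nabla u|(y)\le\la_0+o(1)$, as required.

Finally, let $\mu=f\mm$ with $f\in L^{N,1}(\Om')$, where $\Om'\Subset\Om$. Let $f^{**}(s)$ be the average over $(0,s)$ of the decreasing rearrangement of $|f|\one_{\Om'}$. For $x$ in a compact subset of $\Om'$ and small $t$, we have $\mm(B_t(x))\ge c\,t^N$, where $c>0$ depends on that subset. Therefore
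$${\bf I}_1^\rho(|\mu|)(x)\le\int_0^\rho f^{**}(c\,t^N)\,dt=\frac1{Nc^{1/N}}\int_0^{c\rho^N}s^{1/N}f^{**}(s)\,\frac{ds}s .$$
Since $N>1$ and $f\in L^{N,1}(\Om')$, the right-hand side tends to $0$ as $\rho\to0$.
\end{proof}

\begin{remark}
The curvature assumption cannot be weakened to doubling and a Poincar\'e inequality. Both of these hold on the flat two-dimensional cone of total angle $2\pi/\beta$, where $0<\beta<1$. On that cone the function $r^\beta\cos(\beta\phi)$, in polar coordinates, is harmonic and its gradient is unbounded near the vertex. So \eqref{mainest} fails there already for $p=2$ and $\mu=0$.
\end{remark}

\end{document}
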